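# Conformal dimension rigidity without attainment, and the groups sublinearly bilipschitz equivalent to real hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a hyperbolic group whose boundary is a sphere, or any homogeneous continuum, of dimension $m\ge2$. We prove that if the conformal dimension of the boundary equals $m$, then Γ acts geometrically on $\mathbb H^{m+1}$. Bonk and Kleiner proved this under the assumption that the conformal dimension is attained. As a consequence, every finitely generated group sublinearly bilipschitz equivalent to $\mathbb H^n$ acts geometrically on $\mathbb H^n$. We also determine all compactly generated locally compact groups in this equivalence class.

## 1. Introduction

Write $\mathbb H^n$ for real hyperbolic space. An action is *geometric* if it is continuous, isometric, proper and cocompact. For a hyperbolic group Γ, the (Ahlfors regular) conformal dimension $\operatorname{Confdim}\partial\Gamma$ is the infimum of those $Q$ for which a visual metric is quasisymmetrically equivalent to an Ahlfors $Q$-regular metric. It is at least the topological dimension $\dim\partial\Gamma$.

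Bonk and Kleiner [BK02] proved that if both dimensions equal $m$ *and the infimum is attained*, then Γ acts geometrically on $\mathbb H^{m+1}$. Attainment is a serious hypothesis. Let $\alpha\ne I$ be a unipotent matrix, and let $t\in\mathbb R$ act on $\mathbb R^m$ by $e^{t\alpha}$. The boundary of the negatively curved Lie group $\mathbb R^m\rtimes_\alpha\mathbb R$ is an $m$-sphere of conformal dimension $m$, yet this group is not quasi-isometric to $\mathbb H^{m+1}$ [Xi]. We show that discrete groups cannot behave in this way.

Consider the following condition on a compact metric space $Z$.

> $(C_m)$ The space $Z$ is a nondegenerate continuum, and no connected open subset of $Z$ is separated by a relatively closed subset of dimension at most $m-2$.

It holds for $S^m$. By Krupski's theorem [Kr] it holds for every topologically homogeneous continuum of dimension $m$, such as a Menger compactum or the Pontryagin sphere.

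**Theorem A.** *Let $m\ge2$, and let Γ be a hyperbolic group whose boundary satisfies $(C_m)$. If $\operatorname{Confdim}\partial\Gamma=m$, then Γ acts geometrically on $\mathbb H^{m+1}$.*

In particular, a closed negatively curved manifold of dimension $n\ge3$ has conformal dimension $n-1$ at infinity if and only if it is homotopy equivalent to a real hyperbolic manifold. For the Gromov–Thurston manifolds [GT], the conformal dimension is therefore strictly greater than $n-1$. Their pinching makes it arbitrarily close to $n-1$, so no gap is possible.

A map $f:X\to Y$ of pointed metric spaces is a *sublinear bilipschitz equivalence* (SBE) if, for some $\kappa\ge1$ and some nondecreasing $v(r)=o(r)$,
$$\kappa^{-1}d(x,x')-v(|x|\vee|x'|)\le d(fx,fx')\le\kappa\, d(x,x')+v(|x|\vee|x'|),\qquad d(y,fX)\le v(|y|).$$
Here $|\cdot|$ is the distance to the base point. Pallier [Pa21, §1.2] asked which compactly generated locally compact groups are SBE to a given symmetric space. We answer this for $\mathbb H^n$.

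**Theorem B.** *Let $n\ge3$.*

1. *A finitely generated group is SBE to $\mathbb H^n$ if and only if it acts geometrically on $\mathbb H^n$.*
2. *A compactly generated locally compact group is SBE to $\mathbb H^n$ if and only if it acts geometrically on $\mathbb H^n$ or is commable to $\mathbb R^{n-1}\rtimes_\alpha\mathbb R$ with α unipotent.*

*Commable* means joined by a finite zigzag of continuous proper homomorphisms with cocompact image.

**Theorem C.** *Let $n\ge3$, and let Γ be finitely generated. Suppose that for every $b>1$, Γ is quasi-isometric, or merely SBE, to a complete simply connected Riemannian $n$-manifold with sectional curvature in $[-b^2,-1]$. Then Γ acts geometrically on $\mathbb H^n$.*

In Theorem C the group need not act on these manifolds, and the constants of the equivalences may depend arbitrarily on $b$.

**Previous results.** Theorem A was known when the conformal dimension is attained [BK02]. For $\partial\Gamma\cong S^2$ it follows from the recent proof of Cannon's conjecture [OAI]; see also [BK05a]. The literal analogue of that conjecture fails in every higher dimension, and Theorem A is a substitute for it. Conformal dimension one is treated in [Ma] and [CM].

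Cornulier [Co19] proved SBE rigidity of $\mathbb H^2$ and observed that Cannon's conjecture would settle the case of $\mathbb H^3$. Pallier [Pa21, Theorem C] classified the Lie groups with finitely many components that are SBE to $\mathbb H^n$. Grayevsky [Gr] proved SBE rigidity for lattices in semisimple groups without rank one factors. To my knowledge, Theorem A is new outside the two cases above, and Theorems B and C are new for all $n\ge4$. The other rank one symmetric spaces are not treated here.

**Method.** In §3 we construct one nonconstant function $u$ whose oscillation, raised to the power $m$, is controlled by a measure. The devices used there (record scales, monotone envelopes and an annular estimate) appear in dimension two in [OAI], which also compares translates of such a function in pairs. That proof relies on planar crossing duality, which is unavailable here.

The main new step is §4. Property RD shows that the continua on which all translates of $u$ are constant are quantitatively scarce. Slicing then produces $m$ translates of $u$ whose joint image has positive measure (§5). In §6 we follow the scheme of [BK02], blowing this map up to a map of bounded multiplicity. A capacity estimate replaces the Ahlfors $m$-regular metric used there.

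## 2. Preliminaries

In §§2–6, $m\ge2$ and $Z=\partial\Gamma$ satisfies $(C_m)$. The boundary of a small nonempty open set separates $Z$, so every nonempty open subset of $Z$ has dimension at least $m$.

A visual metric on $Z$ is linearly connected [BK05b]. Replace the distance between two points by the infimal diameter of a connected set containing them, and rescale. We obtain a metric $d(a,b)\asymp e^{-\varepsilon(a|b)}$ of diameter 1 in which **open balls are connected**. Connected open sets are path connected. There is an Ahlfors $D$-regular measure σ on $Z$, for some $D\ge1$ [Coo].

Balls are open unless barred, and $\Lambda B$ is the concentric dilate of $B$. We write $N_t(A)$ for the open $t$-neighbourhood of $A$, and $\operatorname{osc}(f,A)=\operatorname{diam}f(A)$. Implicit constants may depend on fixed data, but not on the varying scales or indices.

### The group action

For $g\in\Gamma$, choose $z_g\in Z$ with $(g|z_g)\ge|g|-O(1)$. Put $r_g=C_0e^{-\varepsilon|g|}$ and $B_g=B(z_g,r_g)$, where $C_0$ is large. The following facts are standard.

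- **(G1)** Every ball of radius $e^{-\varepsilon k}$ lies in some $B_g$ with $|g|=k$. For each Λ, the balls $\Lambda B_g$ with $|g|=k$ have overlap bounded independently of $k$.
- **(G2)** If $a\in\Lambda B_g$ and $b\in Z$, then $d(g^{-1}a,g^{-1}b)\asymp_\Lambda\min\{1,d(a,b)/r_g\}$.
- **(G3)** For each $\delta>0$ there is Λ such that, for all $g$,
$$g\big(Z\setminus B(z_{g^{-1}},\delta)\big)\subset\Lambda B_g,\qquad g\big(Z\setminus\Lambda B_{g^{-1}}\big)\subset B(z_g,\delta).$$
- **(G4)** If $|g|=|h|$ and $\gamma=gh^{-1}$, then $d(z_\gamma,z_g)+d(z_{\gamma^{-1}},z_h)\lesssim r_\gamma^{1/2}$.

Indeed, (G1) expresses the fellow travelling of rays. The others follow from $e^{-\varepsilon(a|g)}\asymp r_g+d(a,z_g)$ and, respectively, the identities
$$(g^{-1}a|g^{-1}b)=(a|b)+|g|-(a|g)-(b|g),\qquad (ga|g)+(a|g^{-1})=|g|,\qquad(\gamma|g)=\tfrac12|\gamma|,$$
which hold up to bounded error. Each $g$ is bilipschitz, and the action is uniformly quasi-Möbius.

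A *zoom at $(z,r)$*, for $r\le1$, is an element $g$ with $z\in B_g$ and $r_g\asymp r$. Zooms exist by (G1).

### The analytic hypothesis

A *$q$-test function* is a Hölder function $\varphi:Z\to\mathbb R$ such that
$$\sup_k\sum_{|g|=k}\operatorname{osc}(\varphi,B_g)^q<\infty .$$
All our results follow from the next theorem.

**Theorem 2.1.** *Suppose that $Z$ satisfies $(C_m)$, $m\geq 2$, and that for every $q>m$ the $q$-test functions are dense in $C(Z)$. Then Γ acts geometrically on $\mathbb H^{m+1}$.*

*Proof of Theorem A from Theorem 2.1.* Given $q>m$, take an Ahlfors $Q$-regular metric $d'$ quasisymmetric to $d$, with $Q<q$. The identity $(Z,d)\to(Z,d')$ is Hölder [He, Ch. 11]. By quasisymmetry, $B_g$ contains a $d'$-ball of radius comparable to its $d'$-diameter. Hence $(\operatorname{diam}_{d'}B_g)^Q\lesssim\mathcal H^Q_{d'}(B_g)$. By (G1), all $d'$-Lipschitz functions are $q$-test functions, and they are dense. ∎

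We assume the hypotheses of Theorem 2.1 until the end of §6.

### Monotone functions

The first lemma is known [Ma]; we include its short proof.

**Lemma 2.2.** *There is $\Lambda_0\geq 2$ such that any two points at distance exactly $r>0$ from a point $z$ are joined by a path in $\{r/\Lambda_0<d(\cdot,z)<\Lambda_0r\}$.*

*Proof.* Otherwise take counterexamples $a_n,b_n,z_n,r_n$ for $\Lambda_0=n$, and zooms $g_n$ at $(z_n,r_n)$. Pass to a subsequence so that $g_n^{-1}a_n$, $g_n^{-1}b_n$, $g_n^{-1}z_n$ converge to $a,b,z$.

By (G2), the sets $g_n^{-1}\bar B(z_n,r_n/n)$ shrink to $z$. By (G3), we may assume that the sets $g_n^{-1}(Z\setminus B(z_n,nr_n))$ either shrink to a point ω or are empty; in the latter case put $\omega=z$. By (G2), $a,b\notin\{z,\omega\}$.

The set $Z\setminus\{z,\omega\}$ is connected by $(C_m)$. So $a$ and $b$ lie in a connected open set whose closure misses $\{z,\omega\}$. Applying $g_n$ for large $n$ gives a contradiction. ∎

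A continuous real function $f$ is *monotone* on an open set $U\ne Z$ if, for each nonempty open Ω with $\bar\Omega\subset U$, its maximum and minimum over $\bar\Omega$ are attained on $\partial\Omega$. Monotonicity passes to locally uniform limits.

We will use the following consequence. If $\bar B(w,r)\subset U$ and $t<f(w)$, then

$$\text{some continuum in }\bar B(w,r)\cap\{f\ge t\}\text{ has diameter at least }r.\tag{2.1}$$

Indeed, take the closure of the component of $w$ in $B(w,r)\cap\{f>t\}$.

The next lemma is a form of Lebesgue's straightening; compare [OAI, §3].

**Lemma 2.3.** *Let $A_0,A_1$ be continua, and let $f\in C(Z)$ satisfy $f\le0$ on $A_0$ and $f\ge1$ on $A_1$. There is $f^*\in C(Z)$, equal to $i$ on $A_i$, such that $\operatorname{osc}(f^*,B)\le\operatorname{osc}(f,B)$ for every ball $B$. Moreover $f^*$ is monotone on every open set of diameter less than $\min_i\operatorname{diam}A_i$.*

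*Proof.* Truncate $f$ to $[0,1]$. With π ranging over paths, set
$$f_1(z)=\sup_{\pi:z\to A_1}\min_\pi f,\qquad f^*(z)=\inf_{\pi:z\to A_0}\max_\pi f_1 .$$
Both functions equal $i$ on $A_i$, and $f_1\le f$, $f_1\le f^*$. For $z,w\in B$, concatenating paths gives $f_1(w)\ge\min\{f_1(z),\inf_Bf\}$. Hence $\operatorname{osc}(f_1,B)\le\operatorname{osc}(f,B)$. Symmetrically, $\operatorname{osc}(f^*,B)\le\operatorname{osc}(f_1,B)$. In particular both functions are continuous.

By definition, every point of $\{f_1>t\}$ is joined to $A_1$ within that set. Likewise every point of $\{f^*<t\}$ is joined to $A_0$ within that set.

Now suppose $f^*(z)>t'>t$. Follow any path from $z$ to $A_1$ until the first point where $f_1\ge t'$. If this initial segment is nontrivial, each of its points $w$ satisfies $f^*(z)\le\max\{t',f^*(w)\}$, so $f^*(w)>t$. From its endpoint, continue to $A_1$ inside $\{f_1>t\}\subset\{f^*>t\}$.

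Thus every nonempty set $\{f^*>t\}$ or $\{f^*<t\}$ is connected and contains $A_1$ or $A_0$. Such a set cannot meet a small open set Ω without meeting $\partial\Omega$. This proves monotonicity. ∎

**Lemma 2.4.** *Let $f$ be monotone on $B(z,R)$, and let $0<t\le R/(12\Lambda_0^2)$. Suppose that a measure μ satisfies $\operatorname{osc}(f,B)^m\le\mu(3B)$ for all balls $B$ of radius at least $t$ with $3B\subset B(z,R)$. Then*
$$\operatorname{osc}(f,B(z,t))^m\lesssim\frac{\mu(B(z,R))}{\log(R/t)}.$$

*Proof.* Let $6\Lambda_0t\le r\le R/(2\Lambda_0)$. By monotonicity there are $a,b$ at distance $r$ from $z$ with $|f(a)-f(b)|\ge\operatorname{osc}(f,B(z,t))$. Join them by the path of Lemma 2.2. Cover this path by boundedly many balls of radius $r/(6\Lambda_0)$ centred on it. This gives
$$\operatorname{osc}(f,B(z,t))^m\lesssim\mu\{r/(2\Lambda_0)<d(\cdot,z)<2\Lambda_0r\}.$$
Sum over $\gtrsim\log(R/t)$ disjoint annuli of this form. ∎

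## 3. A function of critical energy

For $f\in C(Z)$ and $0<s\le1$, define the measure
$$e_s[f]=s^{-D}\operatorname{osc}(f,B(y,s))^m\,d\sigma(y).$$
Cover the connected ball $B(z,\Lambda s)$ by boundedly many balls $B(y_i,s/2)$ centred in it. Each $B(y_i,s/2)$ lies in $B(y,s)$ for every $y\in B(y_i,s/2)$. Therefore
$$\operatorname{osc}(f,B(z,\Lambda s))^m\le C_\Lambda\, e_s[f]\big(B(z,(\Lambda+1)s)\big),\tag{3.1}$$
with $C_\Lambda$ nondecreasing in $\Lambda\geq1$.

Suppose that $g$ multiplies distances in $N_s(A)$ by factors in $[t/\Lambda,\Lambda t]$, where $t\le 1$. Then $gB(y,s)\subset B(gy,\Lambda ts)$ for $y\in A$. So (3.1) and Fubini's theorem give
$$e_s[f\circ g](A)\lesssim_\Lambda e_{ts}[f]\big(N_{(\Lambda+1)ts}(gA)\big).\tag{3.2}$$

Let $L(s)$ be the least cost of a monotone oscillation at relative scale $s$:
$$L(s)=\inf e_{sr}[f](B(z,2r)).$$
The infimum is over $z\in Z$, $0<r\le1/10$, and $f\in C(Z)$ monotone on $B(z,2r)$ with $\operatorname{osc}(f,B(z,r))=1$.

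**Lemma 3.1.** *We have $\inf_{[t,1]}L>0$ for each $t>0$, and $L(s)\lesssim_\beta s^{-\beta}$ for each $\beta>0$.*

*Proof.* The first claim is (3.1). For the second, take a $q$-test function φ that is at most 0 and at least 1, respectively, on two disjoint nondegenerate continua. By Lemma 2.3, a multiple of $\varphi^*$ is a competitor on some fixed small ball. By (G1), $\int\operatorname{osc}(\varphi,B(y,s))^q\,d\sigma\lesssim s^D$. Hölder's inequality gives $e_s[\varphi^*](Z)\lesssim s^{-D(1-m/q)}$. Now take $q$ close to $m$. ∎

For each $n$, the function $L(s)s^{1/n}$ tends to 0 as $s\to0$ and is bounded below on each $[t,1]$. Nearly minimizing it over $[t,1]$, for $t$ small enough, gives $s_n<1/n$ with
$$L(s_n)s_n^{1/n}\le2L(s)s^{1/n}\qquad(s_n\le s\le1).$$
Put $\mu_n[f]=3e_{s_n}[f]/L(s_n)$. Given $t>0$, for all large $n$ we have $L(s_n)\le3L(s_n/r)$ for every $r\in[t,1]$. By the definition of $L$, for these $n$,
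$$\operatorname{osc}(f,B)^m\le\mu_n[f](2B)\tag{3.3}$$
whenever $B$ has radius in $[t,1/10]$ and $f\in C(Z)$ is monotone on $2B$. The threshold for $n$ does not depend on $f$. We pass to subsequences freely.

**Proposition 3.2.** *There are a ball $W$ of diameter less than $1/10$ and functions $f_n\in C(Z)$, monotone on $W$, such that $\sup_n\mu_n[f_n](W)<\infty$ and $f_n$ converges uniformly on $W$ to a nonconstant function $u$. There is a finite measure $\mu_0$ with*
$$\operatorname{osc}(u,B)^m\le\mu_0(3B)\qquad\text{whenever }3B\subset W.\tag{3.4}$$

*Proof.* Choose competitors $(z_n,r_n,h_n)$ for $L(s_n)$ of cost at most $2L(s_n)$, with $h_n(z_n)=0$. Let $g_n$ be a zoom at $(z_n,r_n)$, and put $f_n=h_n\circ g_n$. We may assume that the closures of $g_n^{-1}B(z_n,r_n)$ converge in the Hausdorff metric to a continuum $A$.

By (G2) there is $c>0$ such that $g_nN_{2c}(A)\subset B(z_n,3r_n/2)$ for large $n$. On the connected open set $W_0=N_c(A)$, the functions $f_n$ are monotone. By (3.2), the masses $\mu_n[f_n](W_0)$ are bounded.

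Lemma 2.4 and (3.3) show that the $f_n$ are equicontinuous on $W_0$. Indeed, for each fixed radius $t$ they give the required bound for all but finitely many $n$. A subsequence converges locally uniformly to a function $u$ with $\operatorname{osc}(u,A)=1$.

Let $W\Subset W_0$ be a small ball on which $u$ is nonconstant. Let $\mu_0$ be a weak limit of the measures $\mu_n[f_n]|_W$. Since $\overline{2B}\subset3B$, (3.3) gives (3.4). ∎

The next proposition records a capacity estimate for any tuple of translates of $u$.

**Proposition 3.3.** *Let $\gamma_1=1,\gamma_2,\dots,\gamma_m\in\Gamma$, let $U\Subset\bigcap_i\gamma_i^{-1}W$ be open, and let $F=(u\circ\gamma_1,\dots,u\circ\gamma_m):U\to\mathbb R^m$. The coordinates of $F$ are monotone. There is a finite measure μ on $U$ such that the following hold for every ball $B=B(z,r)$ with $3B\subset U$.*

*(a) $\operatorname{osc}(F,B)^m\le\mu(3B)$.*

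*(b) Let $A_0,A_1\subset B$ be continua of diameter at least $\delta r$. If $\chi\in C^1(\mathbb R^m)$ satisfies $\chi\circ F\le0$ on $A_0$ and $\chi\circ F\ge1$ on $A_1$, then*
$$\int|\nabla\chi|^m\,d(F_*\mu)\ge c(\delta)>0 .$$

*Proof.* Put $F_n=(f_n\circ\gamma_i)_i$. Its coordinates are monotone on $U$, and $F_n\to F$ uniformly on $U$. By (3.2), the measures $\mu_n'=\sum_i\mu_n[f_n\circ\gamma_i]|_U$ have bounded mass. Let μ be a large constant multiple of a weak limit, restricted to $U$. Then (a) follows from (3.3).

For (b), put $h_n=2\chi\circ F_n-\frac12$. For large $n$, Lemma 2.3 applies to $h_n$, and $h_n^*$ is monotone on all balls of radius $\delta r/4$. Cover $B$ by $N(\delta)$ balls of radius $\delta r/8$ centred in $B$. Since $h_n^*(B)\supset[0,1]$, one of them has oscillation at least $1/N(\delta)$. By (3.3),
$$N(\delta)^{-m}\le\mu_n[h_n^*](2B)\le\mu_n[h_n](2B).$$
Uniformly for $y\in2B$,
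$$\operatorname{osc}(h_n,B(y,s_n))\le\big(2|\nabla\chi(F(y))|+o(1)\big)\operatorname{osc}(F_n,B(y,s_n)).$$
Hence $N(\delta)^{-m}\lesssim\int_{2B}|\nabla\chi|^m\circ F\,d\mu_n'+o(1)$. Let $n\to\infty$. ∎

## 4. Flat continua are scarce

Call a continuum $C\subset Z$ *flat* if $u$ is constant on $\gamma C$ for every $\gamma\in\Gamma$ with $\gamma C\subset W$.

Hyperbolic groups have property RD [Jo, dlH]: there is ℓ such that $\|f*f'\|_2\lesssim k^\ell\|f\|_2\|f'\|_2$ whenever $f$ is supported in the ball of radius $k\geq1$ in Γ. For a subset $S$ of this ball, Cauchy–Schwarz gives
$$|S|^2=\|1_S*1_{S^{-1}}\|_1\lesssim|SS^{-1}|^{1/2}k^\ell|S|,$$
and therefore
$$|S|\lesssim k^\ell\,|SS^{-1}|^{1/2}.\tag{4.1}$$
This inequality is the step with no counterpart for the groups $\mathbb R^m\rtimes_\alpha\mathbb R$.

Put $\beta=1/(30D)$, and from now until the end of §5 let $q>m$ be given by
$$\frac{m-1}q=\frac{m-1}m-\frac\beta{2m}.$$

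**Proposition 4.1.** *Let $P\subset W$ be compact and $\delta>0$. Let $K$ be the union of the flat continua in $P$ of diameter at least δ. Suppose that $\varphi_2,\dots,\varphi_m:P\to\mathbb R$ satisfy*
$$\sup_k\sum_{|g|=k}\operatorname{osc}(\varphi_i,P\cap B_g)^q<\infty,$$
*and that $\varphi_m$ is Hölder. Then $\Phi=(u,\varphi_2,\dots,\varphi_m)$ maps $K$ to a Lebesgue null set.*

*Proof.* Let $\alpha>0$ be a Hölder exponent of $\varphi_m$. Take $k$ large, and let $r$ be the common value of $r_g$ for $|g|=k$. We consider only those $g$ of length $k$ for which $B_g$ meets $P$, so that $3B_g\subset W$. Set
$$w(g)=\mu_0(3B_g)+\sum_{i=2}^m\operatorname{osc}(\varphi_i,P\cap B_g)^q.$$
By (G1), $\sum_gw(g)\lesssim1$. We show that the sum of the outer measures of the sets $\Phi(K\cap B_g)$ tends to 0 as $k\to\infty$.

Elements with $w(g)=0$ contribute nothing. There are $\lesssim r^{-\alpha/2}$ elements with $w(g)>r^{\alpha/2}$, and each contributes $\lesssim r^\alpha$. Their total contribution tends to 0.

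Divide the remaining elements into classes
$$\mathcal G_\eta=\{g:\eta/2<w(g)\le\eta\},\qquad\eta=2^{-j}r^{\alpha/2},\quad j\ge0.$$
Then $|\mathcal G_\eta|\lesssim\eta^{-1}$. Fix η, and put
$$\theta=\eta^{(1+\beta)/m},\qquad\rho=\eta^{2\beta}.$$
Call $g\in\mathcal G_\eta$ *bad* if $B_g$ meets three flat continua $C_1,C_2,C_3\subset P$, of diameter at least δ, whose constant values $u(C_i)$ differ pairwise by more than θ.

**Claim.** *For all large $k$ and all η as above, $\mathcal G_\eta$ has at most $\eta^{-3/4}$ bad elements.*

Assume the claim. If $g$ is not bad, then $u(K\cap B_g)$ is covered by two intervals of length $2\theta$. If $g$ is bad, we still have $\operatorname{osc}(u,B_g)\le\eta^{1/m}$ by (3.4). So the contribution of $\mathcal G_\eta$ is at most a constant times
$$\big(\eta^{-1}\theta+\eta^{-3/4}\eta^{1/m}\big)\eta^{(m-1)/q}=\eta^{\beta/2m}+\eta^{1/4-\beta/2m}.$$
The sum over η is $\lesssim r^{\alpha\beta/4m}$, which tends to 0. It remains to prove the claim.

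*Step 1: marked points.* For each bad $g$, fix three continua as in the definition. Each $C_i$ contains points at every distance in $[r,2r)$ from $z_g$. It therefore contains at least $1/(7\rho)$ points of $2B_g$ whose balls of radius $3\rho r$ are disjoint and lie in $3B_g$. By (3.4), one of these points, $a_i$, satisfies
$$\operatorname{osc}(u,B(a_i,\rho r))\le(7\rho\eta)^{1/m}\le\theta/4.\tag{4.2}$$

Partition $Z$ into $\lesssim\rho^{-D}$ sets of diameter at most $c\rho$, where $c$ is a small fixed constant. The *type* of $g$ is the triple of sets containing $g^{-1}a_1,g^{-1}a_2,g^{-1}a_3$. There are $\lesssim\rho^{-3D}$ types.

Let $g,h$ be bad elements of the same type. Write $C_i',a_i'$ for the data of $h$, and put $\gamma=gh^{-1}$. Then $d(g^{-1}a_i,g^{-1}\gamma a_i')\le c\rho$. By (G2) and the choice of $c$, we have $d(a_i,\gamma a_i')<\rho r$. So (4.2) gives
$$|u(a_i)-u(\gamma a_i')|\le\theta/4\qquad(i=1,2,3).\tag{4.3}$$

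*Step 2: γ lies in a small set.* Fix $0<\delta_0<\delta/2$ with $N_{2\delta_0}(P)\subset W$, and take $\Lambda=\Lambda(\delta_0)$ from (G3). By (G4) there is $k_0$, independent of η and of large $k$, such that $|\gamma|>k_0$ implies
$$z_\gamma,\ z_{\gamma^{-1}}\in N_{\delta_0}(P),\qquad3\Lambda r_\gamma<\delta_0 .$$
Assume $|\gamma|>k_0$, and put $\Delta_\pm=\Lambda B_{\gamma^{\pm1}}$. Then $3\Delta_\pm\subset W$. We show that
$$\max\{\operatorname{osc}(u,\Delta_+),\operatorname{osc}(u,\Delta_-)\}>\theta/4.\tag{4.4}$$

Suppose not. The values $u(C_i')$ are more than θ apart, so at most one $C_i'$ meets $\Delta_-$. Say $C_1'$ and $C_2'$ miss it. For $i=1,2$, (G3) gives
$$\gamma C_i'\subset B(z_\gamma,\delta_0)\subset W.$$
By flatness, $u$ is constant on $\gamma C_i'$.

Since $\operatorname{diam}C_i'>2\delta_0$, the continuum $C_i'$ has a point outside $B(z_{\gamma^{-1}},\delta_0)$. By (G3) again, $\gamma C_i'$ meets $\Delta_+$. Hence $|u(\gamma a_1')-u(\gamma a_2')|\le\theta/4$. With (4.3) this gives $|u(a_1)-u(a_2)|\le3\theta/4$, contradicting the choice of $C_1,C_2$. This proves (4.4).

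*Step 3: counting.* Let $S$ be the set of bad elements of one type. By (4.4) and (3.4), each $\gamma\in SS^{-1}$ has $|\gamma|\le2k$ and satisfies
$$|\gamma|\le k_0\qquad\text{or}\qquad\mu_0(3\Lambda B_\gamma)+\mu_0(3\Lambda B_{\gamma^{-1}})>(\theta/4)^m .$$
Applying (G1) at each length gives $|SS^{-1}|\lesssim k\theta^{-m}$. By (4.1), $|S|\lesssim k^{\ell+1}\theta^{-m/2}$. Summing over types, the number of bad elements is at most a constant times
$$k^{\ell+1}\rho^{-3D}\theta^{-m/2}=k^{\ell+1}\eta^{-6D\beta-(1+\beta)/2}\le k^{\ell+1}\eta^{-43/60}.$$
Since $\eta\le r^{\alpha/2}$ is exponentially small in $k$ and $43/60<3/4$, the claim follows. ∎

## 5. Translates of $u$ with image of positive measure

We use three classical facts about separable metric spaces [HW, Chs. III and VI].

- A countable union of closed sets of dimension at most $j$ has dimension at most $j$.
- A compact space of finite dimension $j\ge1$ contains a *Cantor $j$-manifold*: a $j$-dimensional continuum that no closed subset of dimension at most $j-2$ separates.
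- A compact space of dimension at least $j$ has a continuous map to $\mathbb R^j$ with a stable value. After translating and rescaling this map, every continuous map within distance 1 of it has image containing the unit ball.

**Proposition 5.1.** *There are $\gamma_1=1,\gamma_2,\dots,\gamma_m\in\Gamma$ such that the image of $(u\circ\gamma_1,\dots,u\circ\gamma_m):\bigcap_i\gamma_i^{-1}W\to\mathbb R^m$ has positive measure.*

*Proof.* Write $\Omega_j=\bigcap_{i\le j}\gamma_i^{-1}W$ and $F_j=(u\circ\gamma_i)_{i\le j}:\Omega_j\to\mathbb R^j$. We choose the $\gamma_j$ inductively so that
$$Y_j=\{y\in\mathbb R^j:\dim F_j^{-1}(y)\ge m-j\}$$
is non-null, meaning that it has positive outer measure. The case $j=m$ is the proposition, because $Y_m=F_m(\Omega_m)$.

For $j=1$, each value in the interior of the interval $u(W)$ has a fibre separating $W$. By $(C_m)$, this fibre has dimension at least $m-1$.

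Suppose that $1\le j<m$ and $Y_j$ is non-null. Fibres of $F_j$ are σ-compact. So for each $y\in Y_j$ we can choose a Cantor manifold $C_y\subset F_j^{-1}(y)$ of dimension at least $m-j$.

We first show that the set of $y$ for which $C_y$ is flat is null. Fix a countable dense set of $q$-test functions. By the third fact above and Tietze's theorem, for each $y$ there is an $(m-j)$-tuple ψ from this set such that $\psi(C_y)$ contains the unit ball. Also $C_y$ lies in a member $P$ of a fixed compact exhaustion of $\Omega_j$, and has diameter at least some rational $\delta>0$.

There are countably many triples $(\psi,P,\delta)$. Let $Y'$ be the set of $y$ with a given triple and with $C_y$ flat. In the notation of Proposition 4.1,
$$(F_j,\psi)(K)\supset Y'\times(\text{unit ball of }\mathbb R^{m-j}).$$
That proposition applies to $(F_j,\psi)$. The first coordinate is $u$ and the last is Hölder. By (3.4), (G1) and the bilipschitz property of $\gamma_i$, the oscillation sums of $u\circ\gamma_i$ on $P$ are bounded for the exponent $m$, hence also for $q$. So $Y'$ is null, as required.

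For the remaining $y\in Y_j$, there are $\gamma\in\Gamma$ with $\gamma C_y\subset W$ and a nonempty open interval $I\subset u(\gamma C_y)$ with rational endpoints. One pair $(\gamma,I)$ works for all $y$ in some non-null set $Y''$. For $y\in Y''$ and $t\in I$, the set $C_y\cap\{u\circ\gamma=t\}$ separates $C_y$. It therefore has dimension at least $m-j-1$. With $\gamma_{j+1}=\gamma$, we get $Y_{j+1}\supset Y''\times I$, which is non-null. ∎

## 6. Proof of Theorem 2.1

By Proposition 5.1, we can choose $F:U\to\mathbb R^m$ and μ as in Proposition 3.3 so that $F(U)$ has positive measure. Put $\nu=F_*\mu$.

**Lemma 6.1.** *Let $B=B(z,r)$ with $6B\subset U$, and let $A\subset B$ be a continuum of diameter at least $\delta r$. Suppose that $F(A)\subset\bar B(p,t)$ with $t>0$, and that $\nu(\bar B(p,s))\le Ms^m$ for all $s\ge t$. Then $\operatorname{osc}(F,B)\le C(\delta,M)\,t$.*

*Proof.* Let $w\in B$ and $R=|F(w)-p|/(2\sqrt m)$. We must bound $R/t$, so assume $R>2t$. Some coordinate of $F(w)-p$ has absolute value at least $2R$. By (2.1), there is a continuum $A_1\subset2B$ of diameter at least $r$ on which $|F-p|\ge R$.

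Choose a radial $C^1$ function χ that is 0 on $\bar B(p,t)$, is 1 outside $B(p,R)$, and satisfies
$$|\nabla\chi(x)|\le\frac2{|x-p|\log(R/t)}.$$
Summing over dyadic annuli gives $\int|\nabla\chi|^m\,d\nu\lesssim M(\log(R/t))^{1-m}$. Proposition 3.3(b), applied in $2B$, bounds this integral below in terms of δ. Since $m\ge2$, this bounds $R/t$. ∎

**Step 1: choice of a point.** For almost every $p\in\mathbb R^m$, the Lebesgue differentiation theorem gives a constant $a\geq 0$ with $|\nu-a\,\mathrm{Leb}|(\bar B(p,s))=o(s^m)$ as $s\to0$. Only countably many fibres of $F$ have interior. So we can choose such a point $p=F(z)$, with $z\in U$, whose fibre has empty interior.

There is then a constant $M$ with the following property. For each $\lambda\ge1$, all $p'$ sufficiently close to $p$ satisfy
$$\nu(\bar B(p',s))\le Ms^m\qquad\text{for all }s>0\text{ with }s\ge|p'-p|/\lambda .\tag{6.1}$$
For $s\ge|p'-p|$, this follows by comparison with $\bar B(p,2s)$. For smaller $s$, use
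$$\nu(\bar B(p',s))\le a\,\mathrm{Leb}(\bar B(p',s))+o(|p'-p|^m).$$
Note that $M$ does not depend on λ.

Apply Lemma 6.1 with $A$ the closure of $B(z,r)$. For all small $r$ we get
$$0<\operatorname{osc}(F,B(z,2r))\lesssim\operatorname{osc}(F,B(z,r)).\tag{6.2}$$

**Step 2: blow-up.** Let $r_j\to0$ and $R_j=\operatorname{osc}(F,B(z,r_j))$. Let $g_j$ be a zoom at $(z,r_j)$. We may assume that $g_j^{-1}z$ converges. By (G2) there are a small ball $V$ about the limit and a constant Λ such that, for large $j$:

- $B(z,r_j/\Lambda)\subset g_jV\subset B(z,r_j)$;
- $g_j$ multiplies distances in $V$ by factors in $[r_j/\Lambda,\Lambda r_j]$;
- $B(g_jy,tr_j/\Lambda)\subset g_jB(y,t)\subset B(g_jy,\Lambda tr_j)$ whenever $B(y,t)\subset V$.

Put $H_j=(F\circ g_j-p)/R_j$ on $V$. Then $|H_j|\le1$. By (6.1) and (6.2),
$$\mu(B(z,2r_j))\le\nu(\bar B(p,CR_j))\lesssim R_j^m .$$
Lemma 2.4 and Proposition 3.3(a) now show that the $H_j$ are uniformly equicontinuous. A subsequence converges uniformly to a map $H:V\to\mathbb R^m$. By (6.2), $H$ is nonconstant.

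Let $B=B(y,t)\subset V$, and let $A\subset B$ be a continuum of diameter at least $\delta t$. We claim that
$$\operatorname{osc}(H,B)\le C(\delta)\operatorname{diam}H(A).\tag{6.3}$$
Fix $\tau>\operatorname{diam}H(A)$ and points $p_j\in F(g_jA)$. For large $j$ we have $F(g_jA)\subset\bar B(p_j,\tau R_j)$. Since $|p_j-p|\le R_j\to0$, (6.1) applies at $p_j$ for all $s\ge\tau R_j$. Lemma 6.1, applied in $B(g_jy,\Lambda tr_j)$, gives $\operatorname{osc}(H_j,B)\le C(\delta)\tau$. Let $j\to\infty$ and then decrease τ. This proves (6.3).

Taking $B=V$ in (6.3) shows that $H$ is nonconstant on every ball in $V$. It also follows that $\operatorname{osc}(H,2B)\lesssim\operatorname{osc}(H,B)$ whenever $2B\subset V$.

**Step 3: bounded multiplicity.** Let $y_1,\dots,y_N\in V$ be distinct points with $H(y_i)=x$. By the last two properties, for small $\tau>0$ there are radii $t_i$, tending to 0 with τ, such that
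$$\tau\le\operatorname{osc}(H,B(y_i,t_i))\le\operatorname{osc}(H,B(y_i,3\Lambda^2t_i))\le C\tau .$$
Here $C$ is independent of $x$ and $N$. Fix τ so small that the balls $B(y_i,3\Lambda^2t_i)$ are disjoint and lie in $V$.

Put $B_{ij}=B(g_jy_i,\Lambda t_ir_j)$. For large $j$, the balls $3B_{ij}$, $1\le i\le N$, are disjoint, and
$$\operatorname{osc}(F,B_{ij})\ge\tau R_j/2,\qquad F(3B_{ij})\subset\bar B(p+R_jx,\,2C\tau R_j).$$
Proposition 3.3(a) and (6.1) give $N(\tau R_j/2)^m\le M(2C\tau R_j)^m$. Hence $N\le M(4C)^m$.

**Step 4: a quasisymmetric chart.** We use [BK02, Theorem 3.4]. It applies to a compact metric space all of whose nonempty open subsets have dimension at least $m$. It says that a continuous map of bounded multiplicity from such a space to $\mathbb R^m$ restricts to a homeomorphism from some nonempty open subset onto an open subset of $\mathbb R^m$.

Apply it to $H$ on the closure of $\frac12V$. We obtain an open set $V'\subset V$ that $H$ maps homeomorphically onto a Euclidean ball. Choose a ball $V''\subset V'$ with $5V''\subset V$.

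Let $y,a,b\in V''$ with $d(y,a)\le d(y,b)=t$ and $t>0$. The preimage in $V'$ of the segment $[H(y),H(b)]$ is an arc from $y$ to $b$. It has an initial subarc in $B(y,2t)$ of diameter at least $t$. By (6.3),
$$|H(y)-H(a)|\le\operatorname{osc}(H,B(y,2t))\lesssim|H(y)-H(b)|.$$
Thus $H|_{V''}$ is weakly quasisymmetric. Since $V''$ is connected and doubling, $H|_{V''}$ is quasisymmetric [He, Theorem 10.19].

**Step 5: conclusion.** The action of Γ on $Z$ is minimal, so the translates of $V'$ cover $Z$. Hence $Z$ is a closed $m$-manifold.

Let $h_j$ be zooms at the centre of $V''$, with scales tending to 0. By (G3), the complements of $h_j^{-1}V''$ have diameter tending to 0. The maps
$$H\circ h_j:h_j^{-1}V''\to\mathbb R^m\subset S^m$$
are uniformly quasi-Möbius. Compose them with Möbius transformations so that each sends a uniformly separated triple to a fixed triple. They then subconverge to a quasi-Möbius embedding $Z\to S^m$ [BK02, §2]. By invariance of domain this embedding is onto.

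The conjugated action of Γ on $S^m$ is uniformly quasi-Möbius, and it is proper and cocompact on distinct triples. By the theorems of Sullivan [Su] and Tukia [Tu], it is conjugate to a Möbius action. The extension of that action to $\mathbb H^{m+1}$ is geometric. ∎

## 7. Sublinear bilipschitz equivalences

The balls $B_x$, property (G1) and the notion of test function make sense for any locally finite vertex-transitive hyperbolic graph with a base vertex $o$.

**Lemma 7.1.** *Let $X$ be a connected, locally finite, vertex-transitive graph. Suppose that $X$ is SBE to a complete simply connected $n$-manifold $Y$ with curvature in $[-b^2,-1]$. Then $X$ is hyperbolic, $\partial X\cong S^{n-1}$, and the $q$-test functions are dense in $C(\partial X)$ for every $q>(n-1)b$.*

*Proof.* Let $f:X\to Y$ be an SBE. It induces bilipschitz homeomorphisms between asymptotic cones with fixed base point. By homogeneity, all asymptotic cones of $X$ are therefore real trees, and $X$ is hyperbolic. Moreover $f$ induces a homeomorphism $h:\partial X\to\partial Y$, which sends the endpoint of a ray $(x_k)$ to $\lim f(x_k)$. These facts are due to Cornulier [Co11, Co19].

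Base $Y$ at $f(o)$, and identify $\partial Y$ with the unit sphere of $T_{f(o)}Y$. Let $\xi(x)$ be the direction of $f(x)$, chosen arbitrarily if $f(x)=f(o)$. If $x'$ is within a fixed distance of $x$, comparison with $\mathbb H^2$ gives
$$|\xi(x)-\xi(x')|\le2e^{-(f(x)|f(x'))}\le\rho(x),\qquad\text{where }\rho(x)=e^{-|f(x)|+o(|x|)}.$$

For $|x|=k$ we have $|f(x)|\ge k/\kappa-o(k)$. A unit ball of $Y$ contains the images of at most $e^{o(k)}$ vertices of length $k$, since these vertices lie within distance $o(k)$ of each other. By volume comparison, a ball of radius $j$ in $Y$ is covered by $\lesssim e^{(n-1)bj}$ unit balls. Hence, for some $c>0$,
$$\sum_{|x|=k}\rho(x)^q\le e^{o(k)}\sum_{j\ge k/\kappa-o(k)}e^{((n-1)b-q)j}\lesssim e^{-ck}.$$

For $|x|=k\le j$, let $\rho_j(x)$ be the maximum of ρ over the vertices of length $j$ on rays from $o$ to $B_x$. The vertices of length $k$ on these rays are at bounded distance from $x$. Telescoping along rays therefore gives
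$$\operatorname{osc}(h,B_x)\lesssim\sum_{j\ge k}\rho_j(x).$$
Each vertex of length $j$ occurs for boundedly many $x$ of length $k$. By Minkowski's inequality,
$$\sum_{|x|=k}\operatorname{osc}(h,B_x)^q\lesssim e^{-ck}.$$
By (G1), this also shows that $h$ is Hölder. So $\varphi\circ h$ is a $q$-test function for every Lipschitz function φ on $S^{n-1}$. These functions are dense. ∎

*Proof of Theorems C and B(1).* Apply Lemma 7.1 to a Cayley graph, with $b$ arbitrarily close to 1. Then apply Theorem 2.1 with $m=n-1$. The converse in B(1) is the Milnor–Švarc lemma. ∎

*Proof of Theorem B(2).* Commable compactly generated groups are quasi-isometric. For unipotent α, the group $\mathbb R^{n-1}\rtimes_\alpha\mathbb R$ is SBE to $\mathbb H^n$ [Co11]. This proves one direction.

Conversely, let $G$ be SBE to $\mathbb H^n$. Then $G$ is hyperbolic with boundary $S^m$, where $m=n-1$ [Co19].

Suppose first that $G$ fixes a boundary point. Its boundary is a sphere, so $G$ is focal of connected type. It is therefore commable to a purely real Heintze group [CCMT, Co15]. By [Pa21, Theorem C], that group is $\mathbb R^{n-1}\rtimes_\alpha\mathbb R$ with α unipotent.

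Otherwise, divide $G$ by the compact kernel of its boundary action. By [CCMT, Proposition 5.10], either $G$ acts geometrically on a rank one symmetric space, or $G$ is totally disconnected. In the first case the symmetric space is homothetic to $\mathbb H^n$ by [Pa20].

In the second case, $G$ acts geometrically and vertex-transitively on a connected locally finite graph $X$, and faithfully on $\partial X\cong S^m$. By part (1), it suffices to show that the stabilizer of $o$ is finite. We use Yang's theorem, as in [Mj].

If the stabilizer is infinite, the standard reduction of the Hilbert–Smith problem (see [Par]) gives a subgroup $A\cong\mathbb Z_p$ of it. Yang's theorem [Ya] then gives $\dim(\partial X/A)\ge m+2$.

Put $q=m+\frac12$. Since $A$ fixes $o$, it acts on $\partial X$ by uniformly bilipschitz maps. Averaging over $A$ therefore preserves $q$-test functions, by (G1) and Minkowski's inequality. By Lemma 7.1, the $A$-invariant $q$-test functions are dense in $C(\partial X/A)$.

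By the third fact in §5, some $(m+1)$-tuple Ψ of them has image containing a ball of $\mathbb R^{m+1}$. On the other hand, $q<m+1$, so
$$\mathrm{Leb}\,\Psi(\partial X)\le\sum_{|x|=k}\operatorname{osc}(\Psi,B_x)^{m+1}\longrightarrow0 .$$
This contradiction completes the proof. ∎
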